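# One Ising vector suffices: unitary uniqueness theorems for moonshine and shorter moonshine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Frenkel–Lepowsky–Meurman uniqueness conjecture for unitary vertex operator algebras that contain a single Ising vector or admit an automorphism of order 2. We also prove the uniqueness of the shorter moonshine module in the unitary case. This completes the classification of unitary holomorphic vertex operator superalgebras of central charge at most 24 with nonzero odd part.

## 1. Introduction

Call a vertex operator algebra (VOA) $V$ *of moonshine type* if it is strongly rational and holomorphic, has central charge 24, and has $V_1=0$. Frenkel, Lepowsky and Meurman [FLM] conjectured that the moonshine module $V^\natural$ is the only one. The conjecture is open; see [CC] for a recent discussion.

An *Ising vector* is a Virasoro vector generating $L(\frac12,0)$. Lam and Shimakura [LS] classified the Ising vectors of $V_\Lambda^+\subset V^\natural$, and Shimakura [Sh] extended this to all rootless even lattices. In an unknown VOA, the difficulty is to produce Ising vectors at all. A VOA of moonshine type is known to be $V^\natural$ under any of the following assumptions:

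- its Griess algebra is that of $V^\natural$ (Dong–Griess–Lam [DGL]);
- it contains 48 mutually orthogonal Ising vectors (Lam–Yamauchi [LY]);
- it contains two orthogonal Ising vectors (Abe–Lam–Yamada [ALY, Theorem A.1]).

An orthogonal pair gives an involution whose orbifold is the Leech lattice VOA. A single Ising vector does not: the orbifold by its Miyamoto involution again has no weight one vectors.

This is also the unresolved case in the Höhn–Möller classification of holomorphic vertex operator superalgebras (VOSAs) [HM]. That classification is complete only if Höhn's shorter moonshine module $V\!B^\natural$ [H1] has no "fake copies". We settle this case under the assumption of unitarity.

**Theorem 1.** *Let $V$ be a unitary VOA of moonshine type. If $V$ contains an Ising vector, or has an automorphism of order 2, then $V\cong V^\natural$. A unitary counterexample to the conjecture would therefore have a finite automorphism group of odd order.*

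Following [HM], a VOSA is *nice* if it is strongly rational and its irreducible untwisted and canonically twisted modules, other than itself, have positive weights.

**Theorem 2.** *Let $W$ be a nice, unitary, holomorphic VOSA of central charge $47/2$ with $W_{1/2}=W_1=0$. Then $W\cong V\!B^\natural$.*

**Corollary 3.** *There are exactly 969 nice, unitary, holomorphic VOSAs of central charge 24 with nonzero odd part. In every smaller central charge, the list in [HM] is complete for unitary VOSAs.*

We do not prove the full conjecture of [FLM], and unitarity is essential to our argument.

**Method.** An Ising vector determines a quartic form on a Euclidean space of dimension 4371. We show that every contraction of copies of this form that can be computed with at most eight open indices has the same value as in $V^\natural$ (§3). In $V^\natural$, a certain moment tensor of $13{,}571{,}955{,}000$ lines is given by such contractions (§4). The same formula defines operators in the unknown VOA. The norm of a tensor controlling their commutators needs only eight open indices, so the operators commute. Their joint eigenvectors give new Ising vectors, two of which are orthogonal (§5).

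The trace reduction in §3 is a form of Zhu's recursion [Z], combined with the conformal designs of Matsuo and Höhn [Ma, H2]. Recovering points from commuting multiplication operators is the flat extension idea from the moment problem [CF].

## 2. The superalgebra attached to an Ising vector

Let $V$ be of moonshine type. Let $e\in V$ be an Ising vector, with Miyamoto involution $\tau_e$ [Mi], and put $U=V^{\tau_e}$. Call $(V,e)$ *admissible* if $U$ has a real form $U_{\mathbb R}\ni e$ on which the normalized invariant bilinear form is positive definite. Sections 2–5 prove the following.

**Theorem 4.** *If $(V,e)$ is admissible, then $V\cong V^\natural$.*

For homogeneous $A$, write $A_r=A_{(r+\operatorname{wt}A-1)}$. This mode lowers weights by $r$.

By [H2, §§2–3], $V_2$ is a *conformal 11-design*: $\operatorname{Tr}_{V_2}B_0=0$ whenever $B$ has weight at most 11 and is orthogonal to the Virasoro subalgebra. Hence the Matsuo–Norton trace formulae [Ma] hold in $V$ as they do in $V^\natural$. In particular, $e_0$ has eigenvalues $2,0,\frac12,\frac1{16}$ on $V_2$, with multiplicities $1,96256,4371,96256$.

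By [H1, Y1], $U$ is the even part of $F\otimes W$. Here $F$ is the VOSA of one free fermion $\psi$, with conformal vector $e$, and $W$ is a VOSA of central charge $47/2$. For $V=V^\natural$, this is the definition of $V\!B^\natural$. Write $\omega$ for the conformal vector of $W$, and put $X=W_{3/2}$. Then
$$W_0=\mathbb C\mathbf 1,\qquad W_{1/2}=W_1=0,\qquad \dim X=4371,\qquad \dim W_2=96256 .$$

**Lemma 2.1** ([H2]). *If $B\in W$ is even, has weight at most 7, and is orthogonal to the Virasoro subalgebra of $W$, then $\operatorname{Tr}_XB_0=\operatorname{Tr}_{W_2}B_0=0$.*

*Proof.* Apply the 11-design property to $e_{(-1)}^iB$ for $i=0,1,2$. This gives $\sum_hp_i(h)t_h=0$. Here $h\in\{0,\frac12,\frac1{16}\}$, the polynomial $p_i$ is monic of degree $i$, and $t_h$ is the trace of $B_0$ on the $h$-eigenspace of $e_0$ in $V_2$. By Vandermonde, every $t_h$ vanishes. ∎

We use the extended Griess algebra of [Y2]. For $u,v\in X$ and $a,b\in W_2$, put
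$$uv=u_{-1/2}v,\quad au=a_0u=u_{1/2}a,\quad a\cdot b=a_0b,\quad (u|v)\mathbf 1=u_{3/2}v,\quad (a|b)\mathbf 1=a_2b .$$
The products are commutative, and $(a|uv)=(au|v)$. We often regard $a\in W_2$ as an operator on $X$; then $ab$, without a dot, means composition.

The map $\iota u=\sqrt{-1}\,\psi\otimes u$ is an isometry onto the $\frac12$-eigenspace of $e_0$ in $V_2$, and
$$\iota u\cdot\iota v=uv+2(u|v)e.$$
So $X$ and $W_2$ inherit Euclidean real forms from $U_{\mathbb R}$. Fix a real orthonormal basis $(\xi_i)$ of $X$.

Since $(uv)_0=u_{1/2}v_{-1/2}+v_{-1/2}u_{1/2}$ and $W_1=0$, we have $(uv)w=(vw)u$. Therefore the real tensor
$$Q(u,v,w,z)=(uv|wz)$$
is totally symmetric.

Put $x^3=(xx)x$ and $x^5=(xx)x^3$. The relation $2x_{-1/2}^2=(xx)_{-1}$ and skew-symmetry give the first identity below. Applying $(xx)_0$ to $xx$ then gives the second:
$$x_{-1/2}(xx)=\tfrac13L_{-1}x^3,\qquad (xx)\cdot(xx)=\tfrac43\,xx^3. \tag{2.1}$$

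A *supercurrent* is a real unit vector $g\in X$ such that $T_g:=\frac7{30}gg$ satisfies $T_gg=\frac32g$. By (2.1), $T_g\cdot T_g=2T_g$ and $(T_g|T_g)=\frac7{20}$. Put
$$f_g=\tfrac18e+\tfrac58T_g+\tfrac{\sqrt7}8\,\iota g .$$
Direct multiplication gives $f_g\cdot f_g=2f_g$ and $(f_g|f_g)=\frac14$. By positivity, $f_g$ is an Ising vector of $U_{\mathbb R}$.

For two supercurrents, put $s=(g|g')$ and $t=(T_g|T_{g'})=(\frac7{30})^2\|gg'\|^2$. Then
$$2^{10}(f_g|f_{\pm g'})=4+400t\pm112s. \tag{2.2}$$

## 3. Narrow contractions are universal

*Universal* means independent of the admissible pair. We identify tensors on $X$ with multilinear forms and call their arguments *legs*. Consider four operations on tensors:

- permuting legs;
- a *cup*: tensoring with $(u|v)$;
- a *cap*: contracting two legs;
- the operation $H$ on two legs, given by $(H\varphi)(u,v,\dots)=\sum_{i,j}Q(u,v,\xi_i,\xi_j)\,\varphi(\xi_i,\xi_j,\dots)$.

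A *narrow tensor* is a real linear combination of tensors obtained from the scalar 1 by these operations, with never more than eight legs. We regard it as a formula that can be evaluated in any admissible pair.

**Proposition 3.1.** *Narrow scalars are universal. Consequently, a narrow tensor that vanishes for $V^\natural$ vanishes for every admissible pair.*

The adjoint of each operation is again one of the operations. So the inner product of two narrow tensors is a narrow scalar, and the second assertion follows from the first by positivity. To prove the first, we construct a space of functions stable under all four operations.

A *letter* is a variable in $X$, of *size* 1, or a variable in $W_2$, of size 2. Write $\langle w\rangle$ for the coefficient of $\mathbf 1$ in $w\in W$. A *vacuum function* of a list of letters is a universal linear combination of expressions
$$\prod_{a\in S}(a|\omega)\;\langle P\mathbf 1\rangle ,$$
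where $S$ is a set of $W_2$-letters and $P$ is a product of one mode of each remaining letter.

Products of vacuum functions in disjoint letters are vacuum functions. Inserting Virasoro modes into $P$ gives nothing new, since they can be commuted to one end. Substituting $uv$ or $\omega$ for a $W_2$-letter also preserves vacuum functions.

**Lemma 3.2.** *Let $u,v$ be two $X$-letters of a vacuum function. The function is a universal combination of expressions $\prod_{a\in S}(a|\omega)\,(v|Pu)$, where $P$ is a weight-preserving product of modes of the other letters.*

*Proof.* For letters $A^1,\dots,A^k$, locality shows that
$$\prod_{i<j}(z_i-z_j)^4\,\langle Y(A^1,z_1)\cdots Y(A^k,z_k)\mathbf 1\rangle$$
is a polynomial of universal degree. Up to sign, it does not depend on the order of the fields. So the coefficients of the correlation function in one order are finite universal combinations of those in any other order.

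We may thus consider only $\langle v_rPu_{-s}\mathbf 1\rangle$, which vanishes unless $r,s\ge\frac32$. If $s>\frac32$, write $u_{-s}$ as a multiple of $[L_{-1},u_{1-s}]$ and move $L_{-1}$ to the left. If $r>\frac32$, write $v_r$ as a multiple of $[L_1,v_{r-1}]$ and move $L_1$ to the right. All letters are killed by $L_1$, so both steps preserve the form of the expression. They decrease $r+s$, so we reach $r=s=\frac32$. ∎

A *square* is a function $\operatorname{Tr}_X(ABCD)$ in which each factor is a $W_2$-letter or a product $uv$ of two $X$-letters. It has total size 8. For lists of total size at most 8, let $\mathcal G$ be the space of universal combinations of vacuum functions and squares.

**Lemma 3.3.** *Let $P$ be a weight-preserving product of one mode of each letter, of total size at most 8. Then $\operatorname{Tr}_XP\in\mathcal G$. Reordering the four factors of a square changes it by a vacuum function.*

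*Proof.* A *bracket* is an expression formed from distinct letters by products $A_{(n)}B$ with $n\ge0$. A bracket of size $k$ has weight at most $k/2+1$. Supercommutators of modes of brackets are universal combinations of modes of brackets. So a product of modes of $p$ brackets can be reordered, modulo products with fewer factors.

Suppose some mode in such a product has nonzero index. Then some mode $A_r$ has $r<0$. Move it to the left and use
$$\operatorname{Tr}_X(A_rP')=\operatorname{Tr}_{W_{3/2+r}}(P'A_r).$$
The right side is zero or a vacuum function. By induction on $p$, we are left with traces $\operatorname{Tr}_X(A^1_0\cdots A^p_0)$ of even brackets.

The weight of an even bracket is at most its size, with equality only for size and weight 2. So such a trace is a square, or else the total weight of the $A^i$ is at most 7.

In the latter case we show, again by induction on $p$, that the trace is a vacuum function. Put $B=A^1_{(-1)}\cdots A^p_{(-1)}\mathbf 1$. On $X$, the operator $B_0$ is a finite universal sum of products of modes of the $A^i$. The product of the zero modes occurs once, in some order. By the preceding reduction, the other terms give vacuum functions and traces with fewer factors and smaller total weight.

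It remains to treat $\operatorname{Tr}_XB_0$. By Lemma 2.1 we may replace $B$ by its projection to the Virasoro subalgebra. The coefficients of this projection are universal combinations of the vacuum functions $\langle L_{n_1}\cdots L_{n_j}B\rangle$. Zero modes of elements of the Virasoro subalgebra act on $X$ by universal scalars, and $\dim X=4371$. This completes the induction.

Finally, commuting two factors of a square produces three even brackets of total weight at most 7. ∎

**Lemma 3.4.** *Let $\varphi\in\mathcal G$ have $X$-letters $u,v$, and let $a$ be a new $W_2$-letter. Then $\sum_i\varphi(\xi_i,a\xi_i,\dots)\in\mathcal G$.*

*Proof.* If $\varphi$ is a vacuum function, Lemma 3.2 expresses the sum through traces $\operatorname{Tr}_X(a_0P)$. Lemma 3.3 then applies.

Let $\varphi=\operatorname{Tr}_X(ABCD)$ be a square. After reordering, either $A=uv$, or $A=uw$ and $B=vw'$. The summation replaces $A$ in the first case, and $AB$ in the second, by an operator on $X$. By the symmetry of $Q$, its matrix entry at $y,y'\in X$ is, respectively,
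$$\operatorname{Tr}_X\big(a\,(yy')\big)\qquad\text{or}\qquad\operatorname{Tr}_X\big((yw)\,a\,(w'y')\big).$$
These traces have size at most 6, so they are vacuum functions. Apply Lemma 3.2 to $y,y'$. It shows that the operator is a universal combination of products of modes, possibly with a factor $(a|\omega)$. Substitute this into the trace and apply Lemma 3.3. ∎

*Proof of Proposition 3.1.* In Lemma 3.4, substituting $\frac23\omega$ for $a$ gives a cap. Substituting a product of two new $X$-letters gives $H$. Hence $\mathcal G$ is stable under all four operations, as long as there are at most eight legs. An element of $\mathcal G$ with no letters is a universal constant. ∎

We need one way to recognize narrow tensors. A *$j$-word* is an endomorphism of $X^{\otimes j}$ that is a real combination of composites of the four operations, with never more than $j$ legs. Applying a $j$-word to $j$ legs of a narrow tensor gives a narrow tensor.

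A 4-valent graph with free legs, and possibly bare edges, defines a tensor: put $Q$ at each vertex and contract along the edges. A square in eight $X$-letters is the tensor of a 4-cycle.

**Lemma 3.5.** *A forest with $j$ input legs and $j$ output legs is a $j$-word. A square with four inputs and four outputs is a 4-word if the two legs at some vertex are both inputs or both outputs. Forests with at most eight legs, and squares, are narrow.*

*Proof.* A forest without vertices is a composite of caps, cups and permutations. Otherwise some vertex has at least three free legs, and two of them are on the same side. Split this vertex off as an operation $H$ and use induction. For a square, splitting off the given vertex leaves a forest. For the last assertion, apply the word to $j$ cups. ∎

## 4. The moment tensor of the shorter moonshine module

In this section $V=V^\natural$. We write $\mathbb E$ for the average over all supercurrents $g$.

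### 4.1 Known facts

**(a)** The map $f\mapsto\tau_f$ is a bijection from the Ising vectors of $V^\natural$, which are all real, to the class $2A$ of the Monster. The class of $\tau_f\tau_{f'}$ determines $(f|f')$ as follows [C, Mi, H3, ATLAS].

| class | 1A | 2A | 2B | 3A | 6A | 3C | 4A | 4B | 5A |
|---|---|---|---|---|---|---|---|---|---|
| $2^{10}(f\mid f')$ | 256 | 32 | 0 | 13 | 5 | 4 | 8 | 4 | 6 |
| class of the square | 1A | 1A | 1A | 3A | 3A | 3C | 2B | 2A | 5A |

**(b)** The $f_g$ are exactly the Ising vectors $f$ with $(e|f)=\frac1{32}$, and $\tau_{f_g}\tau_{f_{-g}}=\tau_e$. The lines $\mathbb Rg$ correspond to the
$$N=13571955000$$
involutions of class $2A$ in the Baby Monster $\mathbb B$ [HLY, Y2]. Writing irreducible modules by their degrees, the permutation module on these lines is [Hi]
$$1+96255+9458750+4275362520+9287037474 .$$
Also, $W_2=1+96255$ and $\operatorname{Sym}^2X=1+96255+9458750$ [H1, ATLAS].

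**(c)** Let $R_a$ denote multiplication by $a$ on $W_2$, and put $\bar a=(a|\omega)$. The trace formulae [Ma, Theorem 2.1] and [Y2, Theorem 4.11] specialize to
$$\begin{aligned}
\operatorname{Tr}_Xa&=558\bar a, & \operatorname{Tr}R_a&=16384\bar a,\\
\operatorname{Tr}_Xab&=38(a|b)+68\bar a\bar b, & \operatorname{Tr}R_aR_b&=2406(a|b)+2584\bar a\bar b,\\
\operatorname{Tr}_Xabc&=5(a\cdot b|c)+4\Sigma+8\bar a\bar b\bar c,\quad & \operatorname{Tr}R_aR_bR_c&=479(a\cdot b|c)+328\Sigma+384\bar a\bar b\bar c,
\end{aligned}$$
where $\Sigma=(a|b)\bar c+(b|c)\bar a+(c|a)\bar b$. They can also be read off from Norton's formulae on $V_2^\natural$ by inserting quadratic polynomials in $e_0$.

**(d)** A supercurrent $g$ generates the $N{=}1$ algebra $L(\frac7{10},0)\oplus L(\frac7{10},\frac32)$. Its irreducible untwisted modules are itself and $L(\frac7{10},\frac1{10})\oplus L(\frac7{10},\frac35)$; see [HLY, Y2]. Put $T=T_g$. Since $W_{1/2}=W_1=0$, the eigenspace decompositions for $T_0$ are
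$$X=\mathbb Cg\oplus X(0)\oplus X(\tfrac1{10}),\qquad W_2=\mathbb CT\oplus W(0)\oplus W(\tfrac1{10})\oplus W(\tfrac35),$$
with $W(\frac35)=gX(\frac1{10})$. The Virasoro fusion rules give the action on $X$:

- $W(0)$ kills $g$ and preserves $X(0)$ and $X(\frac1{10})$.
- $W(\frac1{10})$ kills $g$ and interchanges $X(0)$ and $X(\frac1{10})$.
- $W(\frac35)$ kills $X(0)$. Moreover $(gz)g=(gg)z=\frac37z$ for $z\in X(\frac1{10})$.

### 4.2 Pairs of supercurrents

Let $\ell$ be the affine function with $\ell(\frac1{784})=\frac1{80}$ and $\ell(\frac1{49})=\frac3{100}$. It is increasing, and $\ell(1)\ne\frac7{20}$. Put
$$\Psi(s,t)=s\,\big(t-\ell(s^2)\big).$$

**Lemma 4.1.** *If $g'\ne\pm g$, then either $s=0$, or $(|s|,t)$ equals $(\frac1{28},\frac1{80})$ or $(\frac17,\frac3{100})$. The last case occurs. The $N$ tensors $g^{\otimes3}$, one for each line, are linearly independent.*

*Proof.* The elements $\tau_{f_g}\tau_{f_{\pm g'}}$ are nontrivial. They differ by $\tau_e$, which commutes with both, so they have the same square. If $s\neq0$, their classes differ by (2.2). By the table, the classes are then $\{3A,6A\}$ or $\{2A,2B\}$. Now (2.2) gives the stated values.

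For Leech vectors $\alpha\ne\pm\beta$ of norm 4, the Ising vectors $\omega^+(\alpha)$ and $\omega^+(\beta)$ of [LS, §3] have inner product $\langle\alpha,\beta\rangle^2/128$. Take simple roots of a sublattice $\sqrt2A_3$, and conjugate the Ising vector of the middle root to $e$. This gives $g,g'$ with $(f_g|f_{g'})=0$. Since $t\ge0$, (2.2) forces $s\neq0$. So the last case occurs.

For fixed $g$, the function $\Psi(s,t)$ is the restriction of a cubic form in $g'$ to unit vectors. It vanishes on every line except $\mathbb Rg$. This proves the independence. ∎

### 4.3 Three identities

Let $\pi=g\otimes g$ be the projection onto $\mathbb Cg$. As operators on $X$, we have $T^2=\frac1{10}T+\frac{21}{10}\pi$. For all $a\in W_2$,
$$T(ag)=\tfrac1{10}\,ag+6(a|T)\,g, \tag{4.1}$$
$$T\cdot(T\cdot a)=-2(a|T)\,T+\tfrac7{10}\,g(ag)+\tfrac1{10}\,T\cdot a, \tag{4.2}$$
and, as operators on $X$,
$$\tfrac{42}5(a|T)\,\pi=TaT+(a|T)T-\tfrac1{20}\big(Ta+aT-T\cdot a\big)-\tfrac7{100}\big(\pi a+a\pi+g(ag)\big). \tag{4.3}$$

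To verify these, take $a$ in one of the four summands of $W_2$ in (d). On these summands, $a\mapsto g(ag)$ is multiplication by $\frac{45}7,0,0,\frac37$, respectively. Identities (4.1) and (4.2) follow at once. The nontrivial blocks of (4.3) are the following.

| $a$ | block | right side of (4.3) |
|---|---|---|
| $W(0)$ | $X(\frac1{10}),X(\frac1{10})$ | $\frac1{100}-\frac1{100}=0$ |
| $W(\frac1{10})$ | $X(0),X(\frac1{10})$ | $-\frac1{20}(\frac1{10}-\frac1{10})=0$ |
| $W(\frac35)$ | $X(\frac1{10}),X(\frac1{10})$ | $\frac1{100}+\frac2{100}-\frac3{100}=0$ |
| $W(\frac35)$ | $g,X(\frac1{10})$ | $\frac3{20}-\frac1{20}-\frac1{10}=0$ |
| $T$ | $X(\frac1{10}),X(\frac1{10})$ | $\frac{1+35+9-45}{1000}=0$ |
| $T$ | $g,g$ | $\frac{3375+525-75-885}{1000}=\frac{42}5\cdot\frac7{20}$ |

From now on we also view $T$ as the 2-leg tensor $(Tu|v)$.

**Lemma 4.2.** *There is a 4-word $\Phi$ with $\Phi(T_g\otimes T_g)=T_g\otimes g\otimes g$ for all $g$.*

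*Proof.* In (4.3), put $a=uv$ and take the matrix entry at $y,y'$. Write $b=yy'$. The left side becomes $\frac{42}5\,T\otimes\pi$. The first two terms on the right are $H$ applied to $T\otimes T$, and $T\otimes T$ itself.

Caps applied to $T\otimes T$ produce $T^2$ and nonzero constant multiples of $T$ and of 1. Hence they also produce $\pi$. From any 2-leg tensor $A$, a cup and one $H$ produce $Aa$, and a second $H$ produces $\operatorname{Tr}_X(Aab)$. This accounts for all remaining terms. Indeed, $(g(ag)|b)=\operatorname{Tr}_X(\pi ab)$, and (c) expresses $(T\cdot a|b)$ through $\operatorname{Tr}_X(Tab)$ and simpler terms. ∎

### 4.4 The fourth moment of $T_g$

**Lemma 4.3.** *The 8-leg tensor $\mathbb E\,T_g^{\otimes4}$ is the value at $V^\natural$ of an element of $\mathcal G$.*

*Proof.* Work over $\mathbb R$. Identify $\mathcal S=\operatorname{Sym}^2W_2$ with the symmetric operators on $W_2$; its dimension is $4632656896$. Define $\mathbb B$-equivariant maps
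$$D:\mathcal S\to\mathcal S,\quad D(A)=\sum_cR_cAR_c,\qquad\quad J:\mathcal S\to\operatorname{Sym}^2X,\quad J(a\otimes a)=aa ,$$
where $c$ runs over an orthonormal basis of $W_2$. The map $D$ is self-adjoint. Identity (4.2) says that
$$D(T\otimes T)=-2\,T\otimes T+\tfrac7{10}J^*\pi+\tfrac1{10}R_T. \tag{4.4}$$

*Two subspaces.* Let $\mathcal S_0\cong W_2\oplus W_2$ be spanned by the elements $a\otimes\omega+\omega\otimes a$ and $R_a$. By (c), it is $D$-stable and contains $J^*(W_2)$. On the pair $(\omega\otimes\omega,\ \mathrm{id})$, and on the pair $(a\otimes\omega+\omega\otimes a,\ R_a)$ for $a\perp\omega$, the map $D$ acts by
$$\begin{pmatrix}0&2584\\4&2406\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}0&328\\4&479\end{pmatrix}.$$

Let $E$ be the orthogonal complement of $W_2$ in $\operatorname{Sym}^2X$, of dimension $9458750$. For $A\in E$, (c) gives
$$(JJ^*A)_{ij}=\sum_{p,r}A_{pr}\operatorname{Tr}_X\big((\xi_i\xi_p)(\xi_j\xi_r)\big)=68\cdot\tfrac94\,A_{ij}=153A_{ij}.$$
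Put $\mathcal S_1=J^*E$.

*The span $Z$ of the $T_g\otimes T_g$.* This is a quotient of the permutation module in (b). It has no constituent of degree $9287037474$, by dimension.

It has a constituent $Z_3$ of degree $9458750$, because $J(T\otimes T)=\frac1{10}T+\frac{21}{10}\pi$ has a nonzero component in $E$. Otherwise $\pi$ would lie in $W_2$, and (c) would make it a combination of $T$ and $\omega$. This is impossible, since $T$ has three eigenvalues on $X$.

It also has a constituent $Z_4$ of degree $4275362520$. Otherwise every quadratic function of $T_g$ would be a quadratic form in $g$. By Lemma 4.2, the quadratic forms in $g$ would then be closed under multiplication by the functions $(a|T_g)$. These functions separate the $N$ lines, so we would get $\dim\operatorname{Sym}^2X\ge N$, which is false.

By (4.4), $D=-2$ on $Z_4$. For $z\in Z_3$, the same identity gives
$$Dz=-2z+\tfrac13J^*Jz=-2z+51z_1,$$
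where $z_1$ is the orthogonal projection of $z$ to $\mathcal S_1$. Hence
$$\|(D-28)z\|^2=441\|z_1\|^2+900\|z-z_1\|^2\ \ge\ 441\|z\|^2. \tag{4.5}$$

*A trace computation.* From (c),
$$\begin{aligned}
\operatorname{Tr}D&=\tfrac12\sum_c\big[(\operatorname{Tr}R_c)^2+\operatorname{Tr}R_c^2\big]=\tfrac12(3154116608+231622298),\\
\operatorname{Tr}D^2&=\tfrac12\sum_{c,d}\big[(\operatorname{Tr}R_cR_d)^2+\operatorname{Tr}(R_cR_dR_cR_d)\big]=\tfrac12(558278151004+111136521574).
\end{aligned}$$
So $\operatorname{Tr}(D-28)^2=3871909653385$. The subspace $\mathcal S_0$ contributes $5676340+96255\cdot206809$, and $Z_4$ contributes $900\cdot4275362520$. What remains is
$$4171308750=441\cdot9458750 .$$
By (4.5), $Z_3$ alone contributes at least this much. Therefore $Z_3=\mathcal S_1$, and $D=28$ on the orthogonal complement $\mathcal S_2$ of $\mathcal S_0\oplus Z_3\oplus Z_4$. Projecting (4.4) to $\mathcal S_2$ now shows that $Z\perp\mathcal S_2$.

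*Conclusion.* As an operator on $\mathcal S$, the tensor $\mathbb E\,T_g^{\otimes 4}$ vanishes on $\mathcal S_2$ and is scalar on $Z_3$ and on $Z_4$. After subtracting a combination of $D-28$ and $J^*J$, it is supported on $\mathcal S_0$. The projection of $a\otimes a$ to $\mathcal S_0$ is an equivariant linear function of the pair $(a\cdot a,\ \bar a\,a)$.

Since $W_2=1+96255$, it follows that $\mathbb E(a|T_g)^4$ is a combination of $\operatorname{Tr}_X(aaaa)$, of $(a\cdot a|a\cdot a)$, and of products of $(a\cdot a|a)$, $(a|a)$ and $\bar a$. Polarizing gives squares and vacuum functions. ∎

### 4.5 The moment tensor

Define symmetric 6-leg tensors
$$m_a=\mathbb E\,(a|T_g)\,g^{\otimes6},\qquad M=\mathbb E\,g^{\otimes6}.$$
Let $m$ be the 8-leg tensor $m(u,v,x_1,\dots,x_6)=m_{uv}(x_1,\dots,x_6)$.

**Proposition 4.4.** *$M$ is a real combination of forests. The tensor $m$ is a real combination of forests and of squares in which $u,v$ lie at the same vertex.*

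*Proof.* Applying $\Phi$ three times to $\mathbb E\,T_g^{\otimes4}$ gives $m$. So $m$ is the value of an element of $\mathcal G$. The same holds for $M$, which is a multiple of a cap of $m$. By (c),
$$\sum_im(\xi_i,a\xi_i,\dots)=38\,m_a+68\cdot\tfrac7{20}\,\bar a\,M.$$
So by Lemma 3.4, $m_a$ is the value of an element of $\mathcal G$ having $a$ as a letter.

Set all six $X$-letters equal to $x$. The only square is then $\operatorname{Tr}_X\big(a(xx)(xx)(xx)\big)$. Arguing as in Lemma 3.2, with $a$ in the first position, the vacuum functions are combinations of $\bar a\langle P\mathbf 1\rangle$ and $(a|P\mathbf 1)$. Here $P$ is a product of six modes of $x$, and $P\mathbf 1$ has weight 0 or 2.

Commuting annihilation modes to the right writes $P\mathbf 1$ through products of creation modes of brackets. Nonscalar brackets have weight at least $\frac32$, so at most one occurs in each product.

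Brackets are combinations of the elements $x_{(n_1)}\cdots x_{(n_k)}x$ with all $n_i\ge0$. By (2.1), those of degrees $1,\dots,5$ in $x$ lie, respectively, in the $\mathbb C[L_{-1}]$-span of
$$x;\qquad xx,\ (x|x)\mathbf 1;\qquad x^3;\qquad xx^3,\ (x|x^3)\mathbf 1;\qquad x^5,\ y:=x_{-1/2}(xx^3).$$
In degree 6 and weight at most 2 we get $xx^5$ and $(x|x^5)\mathbf 1$, together with
$$x_{5/2}y=(x|x^5)\mathbf 1,\qquad x_{1/2}y=(xx)\cdot(xx^3)-xx^5=\tfrac13\,x^3x^3 .$$
The last equality is a polarization of (2.1).

With $a=uv$, all the resulting vacuum functions are forests. The same argument applies to $M$. Now polarize in $x$. All tensors involved are real, so the coefficients can be taken real. ∎

## 5. Proof of Theorem 4

Let $(V,e)$ be any admissible pair. Define $M$ and $m$ by the symmetrized formulas of Proposition 4.4. Let $W'$ be the real span of the products $uv$ of real vectors. The formulas are linear in $a=uv$, so they define $m_a$ for $a\in W'$.

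Regard $M$ and the $m_a$ as symmetric operators on $X_{\mathbb R}^{\otimes3}$. By Lemma 3.5, $M$ is a 3-word and $m$ is narrow. Moreover, $m$ is a 4-word for every division of its legs into two sets of four that keeps $u,v$ together.

**Step 1: rank.** In $V^\natural$, the operator $M$ is positive semidefinite of rank $N$, by Lemma 4.1. Its pseudo-inverse $M^+$ is a real polynomial in $M$, and $MM^+m_a=m_a$.

This last identity, the minimal polynomial of $M$, and the equation $\operatorname{Tr}MM^+=N$ are identities between narrow tensors. By Proposition 3.1, they all hold for $(V,e)$.

**Step 2: commutativity.** Consider the tensor
$$K(u,v,u',v';\,x_1,x_2,x_3;\,y_1,y_2,y_3)=\big(x_1\otimes x_2\otimes x_3\ \big|\ m_{uv}M^+m_{u'v'}\,(y_1\otimes y_2\otimes y_3)\big).$$
Let $\sigma$ interchange $x_1$ and $y_1$. In $V^\natural$, the linear independence of the $g^{\otimes3}$ gives
$$m_aM^+m_b=\mathbb E\,(a|T_g)(b|T_g)\,g^{\otimes6}.$$
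So $K=\sigma K$ there.

The tensor $K$ has ten legs, so Proposition 3.1 does not apply to it directly. However, $(K|\sigma K)$ is a narrow scalar. Write $z,\tilde z,z',\tilde z'$ for triples of indices. Then $(K|\sigma K)$ is the full contraction of
$$\begin{aligned}
&m^{(1)}(u,v,x_1,x_2,x_3,z)\;M^+(z,\tilde z)\;m^{(2)}(u',v',\tilde z,y_1,y_2,y_3)\\
\times\;&m^{(3)}(u,v,y_1,x_2,x_3,z')\;M^+(z',\tilde z')\;m^{(4)}(u',v',\tilde z',x_1,y_2,y_3),
\end{aligned}$$
where the superscripts only label four copies of $m$. Compute it as follows.

1. Start with the narrow tensor $m^{(1)}$.
2. Apply $m^{(3)}$ as a 4-word from $(u,v,x_2,x_3)$ to $(y_1,z')$. The eight open legs are now $x_1,z,y_1,z'$.
3. Apply the 3-word $M^+$ to $z$ and to $z'$.
4. Apply $m^{(2)}$ as a 4-word from $(\tilde z,y_1)$ to $(u',v',y_2,y_3)$.
5. Take the inner product with the narrow tensor $m^{(4)}$.

The scalar $(K|K)$ is computed in the same way. The only change is that after the second step we cap the legs $x_1,y_1$ and replace them by a cup.

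Thus $\|K-\sigma K\|^2=2(K|K)-2(K|\sigma K)$ is universal, and hence zero. By positivity, $K=\sigma K$ for $(V,e)$.

The tensor $K$ is already symmetric in the $x_i$ and in the $y_i$. So it is symmetric in all six of these legs. In particular, $m_aM^+m_b$ equals its transpose:
$$m_aM^+m_b=m_bM^+m_a\qquad(a,b\in W').$$

**Step 3: the eigenvectors are cubes of supercurrents.** The operators $m_aM^+$ on $\operatorname{im}M$ commute. They are self-adjoint for the inner product $(p|M^+p')$. Choose an orthonormal joint eigenbasis $p_1,\dots,p_N\in\operatorname{Sym}^3X_{\mathbb R}$. There are vectors $T_j\in W'$ with
$$M=\sum_jp_j\otimes p_j,\qquad m_a=\sum_j(a|T_j)\,p_j\otimes p_j .$$

In $V^\natural$, take the identity $T_gg=\frac32g$, and identity (4.1) with $a=uv$. Tensor each with $g^{\otimes5}$ and average. The results are linear relations among $m$, $M$, and tensors obtained from them by a cap, a cup or $H$. These relations are narrow, so they hold for $(V,e)$.

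Let $X_j$ be the span of all contractions of $p_j$ with two real vectors. Since the $p_j$ are linearly independent, the relations say that
$$T_jx=\tfrac32x,\qquad T_j(ax)=\tfrac1{10}ax+6(a|T_j)x\qquad(x\in X_j,\ a\in W').$$
Pair the second relation with $y\in X_j$ and use the first. This gives
$$xy=\tfrac{30}7(x|y)\,T_j\qquad(x,y\in X_j).$$

If $x,y\in X_j$ were orthogonal unit vectors, then $0=\|xy\|^2=(xx|yy)=(\frac{30}7)^2\|T_j\|^2$. This is impossible, because $T_jx=\frac32x$. So $X_j$ is a line, and a unit vector $g_j$ in it is a supercurrent. We conclude that
$$M=\sum_{j=1}^Nw_j\,g_j^{\otimes6},\qquad w_j>0,$$
where the $g_j$ span $N$ distinct lines.

**Step 4: an orthogonal pair.** Capping $M$ three times gives $\sum w_j=1$. Let $s_{jk},t_{jk}$ be the invariants of the pair $g_j,g_k$. For $i+l\le3$, the sum
$$\sum_{j,k}w_jw_k\,s_{jk}^{2i}\,t_{jk}^{\,l}$$
is obtained from two copies of $M$ by caps, $l$ operations $H$, and an inner product. So it is universal.

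First apply this to $\Psi^2$. By Lemma 4.1,
$$\sum_{j,k}w_jw_k\Psi(s_{jk},t_{jk})^2=\Psi(1,\tfrac7{20})^2/N .$$
Since $\sum w_j^2\ge1/N$, the diagonal terms already contribute at least this much. Hence $\Psi(s_{jk},t_{jk})=0$ for all $j\ne k$.

Next apply it to $s^2(1-s^2)(s^2-\frac1{784})$. In $V^\natural$ the sum is positive, by Lemma 4.1. So, after a change of sign, there are supercurrents $g,g'$ for $(V,e)$ with
$$\tfrac1{28}<s<1,\qquad t=\ell(s^2).$$
By (2.2),
$$2^{10}(f_g|f_{g'})=4+400\,\ell(s^2)+112s.$$
The right side is strictly increasing for $s>0$. It equals 13 at $s=\frac1{28}$ and 32 at $s=\frac17$.

We now use Sakuma's theorem [S, Theorem 4.4]. It applies to a real VOA of CFT type with zero weight one space and positive definite invariant form. It says that distinct Ising vectors $f,f'$ satisfy
$$2^{10}(f|f')\in\{0,4,5,6,8,13,32\}.$$
Applied in $U_{\mathbb R}$, it forces $s=\frac17$ and $t=\frac3{100}$. Then $(f_g|f_{-g'})=0$ by (2.2).

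The zero mode of $f_g$ is positive semidefinite, and $(f_g\cdot f_{-g'}|f_{-g'})=2(f_g|f_{-g'})=0$. So $f_g\cdot f_{-g'}=0$, and these are two mutually orthogonal Ising vectors of $V$. By [ALY, Theorem A.1], $V\cong V^\natural$. ∎

## 6. Proofs of the main results

### Theorem 1: the case of an Ising vector

Let $\theta$ be the antilinear involution of the unitary structure. Its fixed points form a positive definite real form of $V$. By Theorem 4, it suffices to find an Ising vector fixed by $\theta$.

The group $\operatorname{Aut}V$ is linear algebraic [DG]. It is closed under the adjoint $\gamma\mapsto\theta\gamma^{-1}\theta$. So it is reductive, and every finite subgroup is conjugate into its unitary subgroup [Mo]. After conjugating the given Ising vector $e$, we may assume that $\tau_e$ commutes with $\theta$. Then $\tau_{\theta e}=\tau_e$.

On $V_2$, the involution $\tau_e$ is a cubic polynomial in $e_0$. The Matsuo–Norton formulae therefore give
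$$\operatorname{Tr}_{V_2}(\tau_ea_0)=\alpha(a|e)+\beta(a|\omega_V)\qquad(a\in V_2),$$
with $\alpha,\beta$ independent of $e$. The trace is $2+\frac{4371}2-\frac{96256}{16}<0$ at $a=e$, and $8744>0$ at $a=\omega_V$. Hence $\alpha\ne0$, so $\tau_e$ determines $e$. It follows that $\theta e=e$.

### Theorem 1: the case of an involution

Let $\gamma$ have order 2, and put
$$Z(\tau)=\operatorname{Tr}_V\gamma\,q^{L_0-1}=q^{-1}+O(q).$$
We use the orbifold theory of [DLM, CM, EMS]. The twisted module $V(\gamma)$ has character $Z(-1/\tau)$. Its weights lie in $\rho+\frac12\mathbb Z_{\ge0}$, where $\rho\in\frac14\mathbb Z$ is the lowest weight. On the imaginary axis we have $|Z|\le j-744$, so $\rho\ge0$.

The function $Z$ is modular for $\Gamma_0(2)$. Its character is trivial at the cusp $\infty$ and equals $e^{4\pi i\rho}$ at the cusp 0. Use the Hauptmodul
$$h=\eta(\tau)^{24}/\eta(2\tau)^{24}=q^{-1}-24+276q-\cdots .$$
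It satisfies $h(-1/\tau)=4096/h(\tau/2)$ and equals $-64$ at the elliptic point.

Suppose $\rho\notin\frac12\mathbb Z$. Then $Z/\sqrt{h(h+64)}$ is a polynomial in $h^{-1}$. The conditions at the two cusps force
$$Z=\sqrt{h(h+64)}\,\big(1-8h^{-1}+\kappa h^{-2}\big)$$
for some constant $\kappa$. With $d=2^{-15}\kappa$, this gives
$$Z(-1/\tau)=d\,q^{-3/4}-(1+4d)\,q^{-1/4}+\cdots .$$
One of these coefficients is negative, which is impossible.

So $\rho\in\frac12\mathbb Z$, and $Z=h+24+\kappa_1h^{-1}+\kappa_2h^{-2}$. Put $n_k=\dim V(\gamma)_k$. Expanding at the cusp 0 gives
$$n_1=24\,(1-n_0-n_{1/2}).$$
There are three cases.

- **$n_0=1$.** Then $n_{1/2}=0$ and $Z=j-744$. So $\gamma=1$, a contradiction.
- **$n_{1/2}=1$.** Then $V^\gamma$ and the half-integer weight part of $V(\gamma)$ form a VOSA whose weight $\frac12$ space generates a free fermion [EMS, HM]. So $V^\gamma$ contains an Ising vector, and the previous case applies.
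- **$n_1=24$.** We argue as in [LY]. The orbifold of $V$ by $\gamma$ has a 24-dimensional weight one Lie algebra. The inverse orbifold involution acts on it as $-1$, so it is abelian. By [DM], the orbifold is the Leech lattice VOA. The involution is a lift of $-1$, and all such lifts are conjugate. Hence $V\cong V^\natural$.

Finally, a reductive group without involutions is finite of odd order. ∎

### Theorem 2

The VOSA $F\otimes W$ is nice, unitary and holomorphic of central charge 24. Its weight $\frac12$ space is a line, so the conformal vector $e$ of $F$ is real. By [HM, §3], its even part $U$ extends to a strongly rational holomorphic VOA $V=U\oplus R$, where $R$ is a summand of the canonically twisted module. Since $\psi$ acts on that module with integral modes, $\tau_e=-1$ on $R$. So $V^{\tau_e}=U$.

Put $\chi=q^{-1/48}\prod_{n\ge1}(1+q^{n-1/2})$. The character of $W$ is a combination of $\chi^{47}$ and $\chi^{23}$ [H1, HM]. Since $W_{1/2}=0$, the character of $F\otimes W$ is $\chi^{48}-47\chi^{24}$. The twisted character is obtained by replacing $\chi^{24}$ with $-2^{12}q\prod(1+q^n)^{24}$. It begins in weight 2, so $V_1=0$.

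Thus $(V,e)$ is admissible, and $V\cong V^\natural$ by Theorem 4. All Ising vectors of $V^\natural$ are conjugate. Hence the even part of $W$, and its odd part as a module, are those of $V\!B^\natural$. By the uniqueness of simple current extensions, $W\cong V\!B^\natural$. ∎

### Corollary 3

By [HM], a nice holomorphic VOSA of central charge 24 with nonzero odd part is either one of 969 listed ones, or is $F\otimes W$ for a fake copy $W$ of $V\!B^\natural$. The proof of Theorem 2 used only the unitarity of $F\otimes W$, so it excludes unitary examples of the second kind. The 969 listed VOSAs are unitary by Gaudio [G]. The statement for smaller central charges follows by tensoring with free fermions, as in [HM]. ∎
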